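# Pinching of negatively Ricci curved manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every manifold of dimension $n\ge3$ carries a complete metric whose Ricci curvature lies between $-1-C/\sqrt n$ and $-1$, where $C$ is an absolute constant. For large classes of manifolds we obtain arbitrarily good pinching in a fixed dimension.

## I. Introduction

A curvature can be restricted by its sign or, more severely, by pinching. For Ricci curvature the extreme case of pinching is the Einstein condition. Negative Ricci curvature has no topological consequences in dimensions $\ge3$, whereas the Einstein condition has strong ones in dimensions 3 and 4. One would like to know how much pinching is possible on an arbitrary manifold.

Gao and Yau [GY] found metrics with Ricci curvature $r(g)<0$ on all closed three-manifolds, and Brooks [Br] obtained bounds that do not depend on the manifold.

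The general existence theorem is due to Lohkamp [L1, L2]. It gives constants $a(n)>b(n)>0$ such that every $M^n$, $n\ge3$, has a complete metric with
$$-a(n)<r(g)<-b(n).$$
He later proved density theorems and $h$-principles for upper Ricci bounds [L3, L4]. His constants come from a covering argument, and we know of no bound for $a(n)/b(n)$ that is independent of $n$. The question whether this ratio can approach 1 in high dimensions is, as we recall, also his.

We show that it can. In place of local deformations we use a handle decomposition of the manifold. Handles of index at most $n-2$ cost an arbitrarily small error. The remaining ones are treated with a product of many hyperbolic surfaces, over which the error can be spread.

## II. New results

Manifolds in the theorems are smooth, connected and without boundary. They need not be compact or orientable. Inequalities for $r(g)$ refer to its eigenvalues.

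**Theorem 1.** *There is an absolute constant $C$ such that every manifold $M^n$, $n\ge3$, has a complete metric $g$ with*
$$-1-\frac{C}{\sqrt n}<r(g)<-1 .$$

Thus $a(n)$ and $b(n)$ can be chosen independently of $n$. They can also be chosen with $a(n)/b(n)\to1$, which is the best possible limit. Lohkamp's theorem enters the proof only for finitely many small $n$.

If the two top indices do not occur, the dimension need not be large.

**Theorem 2.** *Suppose that $M^n$, $n\ge3$, has a proper Morse function $M\to[0,\infty)$ whose critical points have index at most $n-2$. Then for every $\varepsilon>0$ it has a complete metric with $-1-\varepsilon<r(g)<-1$.*

This covers all vector bundles of rank $\ge2$ over arbitrary manifolds, and all Stein manifolds of complex dimension $\ge2$. There is a related statement for connected sums.

**Theorem 3.** *Let $M^n$, $n\ge5$, be closed and simply connected, and let $\varepsilon>0$. There is an $R$ with the following property. If a complete hyperbolic manifold $X^n$ contains an embedded ball of radius $R$, then $M\#X$ has a complete metric with $-1-\varepsilon<r(g)<-1$.*

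*Remark.* The ratio cannot be close to 1 on all manifolds of dimension 3 or 4. For $n=3$, the condition $-2<r(g)<-1$ forces negative sectional curvature. For closed four-manifolds it forces $\chi>0$, by the Gauss–Bonnet formula.

We do not decide whether every manifold of a *fixed* dimension $n\ge5$ admits arbitrarily good pinching. Proposition 2 below reduces this, for $n\ge 6$, to a question about the discs $D^{n-1}$ and $D^n$.

## III. The proof

There are two main parts.

1. Let $\Sigma$ be a hyperbolic surface. We construct an almost Einstein metric on $D^p\times\Sigma^l$ whose boundary looks like an arbitrarily large horosphere, with the metric expanding inwards.
2. We show that almost Einstein metrics which expand outwards can be extended over handles.

Together they give a metric on $S^n$, and this metric supplies the handles of index $n-1$ and $n$.

Symmetric two-tensors are measured in the operator norm. A metric on an $n$-manifold is called *$\varepsilon$-Einstein* if
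$$|r(g)+(n-1)g|\le(n-1)\varepsilon .$$
For $\varepsilon<1/4$, a constant multiple of such a metric satisfies $-1-6\varepsilon<r<-1$.

We use the standard formulas for a multiply warped product $g=g_B+\sum e^{2u_i}g_i$ on $B\times\prod Z_i$, where $u_i\in C^\infty(B)$ (cf. [Be, Ch. 9]). Let $d_i=\dim Z_i$, $r(g_i)=\lambda_ig_i$ and $U=\sum d_iu_i$, and write $\Delta_U=\Delta+\langle\nabla U,\nabla\,\cdot\,\rangle$. Then $r(g)$ is block diagonal, with
$$r(g)|_B=r(g_B)-\nabla^2U-\sum d_i\,du_i^2,\qquad r(g)|_{Z_i}=(\lambda_ie^{-2u_i}-\Delta_Uu_i)\,g|_{Z_i}.\tag{1}$$

### Part (1). A metric on $D^p\times\Sigma^l$

Fix a closed orientable surface $(\Sigma,h)$ of curvature $-1$. By Nash's theorem [N] there is a smooth isometric embedding $\iota:\Sigma\to\mathbb R^N$, and we take $N\ge4$. Put $J=2N+2$ and identify $\mathbb R^J$ with $\mathbb C^{N+1}$.

In this part, $C$ and the constants in $O(\cdot)$ depend only on these choices. In particular they do not depend on $n$.

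Write $n=p+2l$ with $p\in\{3,4\}$. Let $\gamma_*$ be the product metric $g_{S^{p-1}}+h+\dots+h$ on $S^{p-1}\times\Sigma^l$.

**Proposition 1.** *For all sufficiently large $n$ and every $L\ge n$, there is a metric on $D^p\times\Sigma^l$ with $|r(g)+g|\le C/\sqrt n$ which equals*
$$dt^2+L^2e^{2t/\sqrt{n-1}}\gamma_*,\qquad t\ge0,$$
*near the boundary $\{t=0\}$.*

The tool is the following lemma. It rests on a fact familiar from Kaluza–Klein reduction: volume-preserving changes of the fibre subtract a pullback metric from the Ricci tensor of the base. With many factors, very small changes suffice.

In the setting of (1), let $f:B\to\mathbb R$ and $\phi:B\to\mathbb R^J$ be smooth, and put $V=U+f$. Define the *modified Ricci tensor* by its blocks
$$\mathcal R_B=r(g_B)-\nabla^2V-\sum d_i\,du_i^2-\phi^*g_{\rm Eucl},\qquad \mathcal R_i=\lambda_ie^{-2u_i}-\Delta_Vu_i.\tag{2}$$

**Lemma 1.** *Let $I$ be a set of $2J\nu$ indices with $(Z_i,g_i)=(\Sigma,h)$. Suppose that the $u_i$, $i\in I$, all equal one function $u\ge0$ with $|du|\le\nu^{-1/2}$. Suppose also that*
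$$|\phi|,\ |\Delta_V\phi|,\ |f|,\ |df|,\ |\Delta_Vf|\ \le C.\tag{3}$$
*Then the $u_i$, $i\in I$, can be changed so that the Ricci tensor of the new metric differs from (2) by $O(\nu^{-1/2})$. Nothing is changed where $\phi$ and $f$ vanish.*

*Proof.* Let $e_i$, $i\in I$, run $\nu$ times through the standard basis vectors of $\mathbb R^J$ and their negatives. Replace $u_i$ by
$$\tilde u_i=u+\frac{\langle e_i,\phi\rangle}{2\sqrt\nu}+\frac f{4J\nu}.$$
Since $\sum e_i=0$ and $\sum e_i\otimes e_i=2\nu\,\mathrm{Id}$, the function $U$ becomes $V$, and
$$\sum_I2\,d\tilde u_i^2=\sum_I2\,du^2+\phi^*g_{\rm Eucl}+2\,du\,df+\frac{df^2}{4J\nu}.$$
The last two terms are $O(\nu^{-1/2})$. So are $e^{-2\tilde u_i}-e^{-2u}$ and $\Delta_V(\tilde u_i-u)$. Now apply (1). ∎

*Proof of Proposition 1.* We build the metric from the boundary inwards. Say that it is in *state $j$* on a $t$-interval if it has the form
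$$dt^2+e^{2u}(g_{S^{p-1}}+h_1+\dots+h_j)+h_{j+1}+\dots+h_l,\qquad u'=(p-1+2j)^{-1/2},\quad e^u\ge L.$$
Here $h_i$ is the metric $h$ on the $i$-th surface. The factors inside the bracket are called *expanding* and the others *frozen*. By (1), such a metric has $r(g)=-g+O(L^{-2})$.

We start in state $l$. Steps A and B lead from state $j+1$ to state $j$, and Step C closes off state 0.

Put $\nu=\lfloor(l-1)/4J\rfloor$. While the surface with number $j+1$ is being frozen, either $2J\nu$ of the other surfaces are expanding or $2J\nu$ of them are frozen. We take these as the set $I$ in Lemma 1. In Step C we take any $2J\nu$ surfaces.

Since $\nu\ge n/C$, it suffices to construct data that satisfy the hypotheses of Lemma 1 and have modified Ricci curvature $-1+O(1/n)$. The functions $\phi$ and $f$ must vanish whenever we are in one of the states.

**Step A. Stopping the expansion of one surface.** Let $m=p-1+2j\ge2$. The base $B$ is an interval times the surface with number $j+1$. We use a new coordinate $\tau$, with $dt=\sqrt E\,d\tau$. Dots denote $\tau$-derivatives and primes denote $t$-derivatives.

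The other expanding factors have total dimension $m$. We give them the scale $e^u=\mu e^\tau$, where the constant $\mu\geq L$ is chosen below. Put
$$g_B=E\,d\tau^2+\mu^2e^{2w}h,\qquad \phi=(\rho e^{i\mu\iota_1},\dots,\rho e^{i\mu\iota_N},\psi).$$
Here $E,w,\rho,\psi$ and $f$ are real functions of $\tau$. Then
$$\phi^*g_{\rm Eucl}=(N\dot\rho^2+\dot\psi^2)\,d\tau^2+\mu^2\rho^2h .$$

Let $H=(m\tau+2w+f)'$. A function $\xi(\tau)$ has $\Delta_V\xi=\xi''+H\xi'$. The modified Ricci tensor is diagonal and equals $-1$ on the frozen factors. Omit for the moment the intrinsic curvature terms $\lambda_ie^{-2u}$ and $-\mu^{-2}e^{-2w}$. The negatives of the remaining eigenvalues are then
$$\Delta_V\tau,\qquad \Delta_Vw+\rho^2e^{-2w},\qquad H'+\frac{m+2\dot w^2+N\dot\rho^2+\dot\psi^2}{E}.\tag{4}$$
They belong to the expanding factors, the surface in $B$, and $\partial_t$, respectively. We first make all three equal to 1 for all $\tau\in\mathbb R$.

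Put
$$\beta=\frac1{1+e^{2\tau}},\qquad\sigma=1-\beta,\qquad\omega=\frac1{\cosh\tau},\qquad e^{2w}=\sigma .$$
Then $\dot w=\beta$, $\dot\beta=-2\beta\sigma$, $\beta\sigma=\omega^2/4$, and $|\dot\omega|,|\ddot\omega|\le\omega$. For a constant $\Lambda>0$ define
$$E=m+2\beta^2+\Lambda\omega,\qquad\rho=\sigma\sqrt{1+2\beta/E},\qquad \dot f=\Lambda\omega-2\beta\sigma+\frac{\dot E}{2E},$$
with $f(-\infty)=0$. This gives $m+2\dot w+\dot f=E+\dot E/2E$, and therefore
$$\Delta_V\xi=\dot\xi+\frac{\ddot\xi}E,\qquad EH'=\frac{\dot E}2+\frac{\ddot E}{2E}-\frac{3\dot E^2}{4E^2}.\tag{5}$$
So the first two expressions in (4) equal 1. The third equals 1 exactly when
$$\dot\psi^2=\Lambda\omega-N\dot\rho^2-\frac{\dot E}2-\frac{\ddot E}{2E}+\frac{3\dot E^2}{4E^2}.\tag{6}$$

We have $E\ge2$ and $|\dot E|\le4E$. With $C$ independent of $\Lambda$ and $m$, it follows that
$$|\dot\rho|\le C\omega^2,\qquad|\dot E|,\ |\ddot E|\le\Lambda\omega+C\omega^2 .$$
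Hence the right side of (6) is at least $\Lambda\omega/4-C\omega^2$. Fix an absolute constant $\Lambda$ for which this is at least $\omega$. Define $\psi$ by (6), with $\dot\psi>0$ and $\psi(-\infty)=0$.

The right side of (6) and its derivative are $O(\omega)$. Thus $\dot\psi,\ddot\psi=O(\sqrt\omega)$. Also $\dot f,\ddot f,\dot\rho,\ddot\rho=O(\omega)$. So $f$, $df$ and $\phi$ are bounded, and by (5) so are $\Delta_Vf$, $\Delta_V\psi$ and $\Delta_V\rho$. The remaining part of $\Delta_V\phi$ has components
$$\rho e^{-2w}\mu^{-2}\Delta_he^{i\mu\iota_k}.$$
These are bounded because $\rho e^{-2w}\le\sqrt2$ and $\mu\ge1$. This proves (3).

If $I$ consists of expanding surfaces, then $|du|=E^{-1/2}\le m^{-1/2}\le\nu^{-1/2}$, as Lemma 1 requires. If it consists of frozen surfaces, their warping functions $u_i$ vanish.

Next we cut off the two ends. As $\tau\to\pm\infty$, the functions $E,f,\psi,\rho$ and $w-\min(\tau,0)$ converge, and their derivatives tend to zero. On $T\le|\tau|\le T+1$, interpolate each of them to its limit with a fixed cutoff function.

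The expressions (4) depend continuously on $E$, on the first two derivatives of the data, and on $\rho^2e^{-2w}$. The last quantity tends to 0 at the left end and to 1 at the right end, both before and after the change. So for large $T=T(n)$ the expressions (4) stay within $1/n$ of 1. The bounds (3) and the inequality $E\ge m$ persist.

Let $u_0$ be the last value of $u$ reached in state $j+1$. Choose $\mu=e^{u_0+T+2}$ and start at $\tau=-T-2$. For $\tau\le-T-1$ we have $E=m+2$, $w=\tau$, $\phi=0$ and $f=0$, so the new data continue state $j+1$. Both $e^u$ and $\mu e^w$ are at least $L$ throughout. Hence the omitted curvature terms are $O(L^{-2})$.

**Step B. Shrinking that surface.** For $\tau\ge T+1$ we have $u'=m^{-1/2}$, the function $f$ is constant, and
$$g_B=dt^2+\ell^2h,\qquad\phi=(e^{is\iota_1},\dots,e^{is\iota_N},\psi(\infty)),$$
with $\ell=s=\mu$.

Consider these data for arbitrary constants $\ell\ge1$ and $0\le s\le\ell$. The modified Ricci curvature is $-(1+s^2)/\ell^2$ on the surface in $B$, and $-1+O(L^{-2})$ in all other directions. Moreover $|\Delta_V\phi|\le C(s+s^2)/\ell^2\le C$.

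Move $(\ell,s)$ along a segment from $(\mu,\mu)$ to $(\sqrt{1+\mu^2},\mu)$, and then along $\ell^2=1+s^2$ to $(1,0)$. Now $\phi$ is constant, and we move the constants $\phi$ and $f$ linearly to zero. At every point of this compact path, (3) holds and the modified Ricci curvature is $-1+O(L^{-2})$.

Traverse the path smoothly as $t$ increases, pausing at its corners and ends, and keep $u'=m^{-1/2}$. Every additional term in (2) and (3) contains a first or second $t$-derivative of a parameter, with a coefficient bounded in terms of $n$ and $\mu$. If we move slowly enough, these terms add up to less than $1/n$. The expanding factors only grow in the meantime. We arrive in state $j$.

**Step C. Closing the sphere.** We are in state 0. Put $m=p-1\in\{2,3\}$ and $f=0$, and let $B$ be an interval times $S^m$. With $w,\beta,\sigma$ as before and $\theta\in S^m\subset\mathbb R^p$, put
$$g_B=m\,d\tau^2+\mu^2e^{2w}g_{S^m},\qquad\phi=(\rho e^{i\mu\theta_1},\dots,\rho e^{i\mu\theta_p},e^{i\psi}-1)\in\mathbb C^{p+1}\subset\mathbb R^J.$$
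Apart from the intrinsic curvature of the sphere, the eigenvalues of $-\mathcal R_B$ are
$$\frac{\ddot w}m+\dot w^2+\rho^2e^{-2w},\qquad\ddot w+\dot w^2+\frac{p\dot\rho^2+\dot\psi^2}m .$$
Both equal 1 if
$$\rho=\sigma\sqrt c,\qquad c=1+(1+2/m)\beta,\qquad\dot\psi^2=m\sigma(1+3\beta)-p\dot\rho^2 .$$

Differentiation gives $0\le\dot\rho\le2\beta\sigma\sqrt c$. Since $\beta^2\sigma\le4/27$, we obtain $\dot\rho^2\le\frac{16}{27}\sigma(1+3\beta)$. As $m-\frac{16}{27}p\ge\frac29$, the required value of $\dot\psi^2$ is at least $2\sigma/9$. This value and its derivative are $O(\sigma)$. So there is an increasing solution with $\psi(-\infty)=0$ and $\dot\psi,\ddot\psi=O(\sqrt\sigma)$. The bounds (3) follow as in Step A.

As $\tau\to+\infty$, the function $\psi-\sqrt m\,\tau$ converges exponentially, with its derivatives. Cut off both ends and choose $\mu$ as in Step A, using $\psi-\sqrt m\,\tau$ in place of $\psi$ at the right end. The left end then continues state 0.

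At the right end, $x=(\mu\theta,\psi)$ embeds $B$ isometrically as a round cylinder in $\mathbb R^{p+1}$, and
$$\phi=(e^{ix_1},\dots,e^{ix_p},e^{ix_{p+1}}-1).$$
Close this cylinder by a fixed smooth convex cap, scaled by $\mu$, and define $\phi$ on the cap by the same formula. There we have $\phi^*g_{\rm Eucl}=g_B$, $r(g_B)=O(\mu^{-2})$ and $\Delta\phi=O(1)$. So the required estimates hold on the cap as well.

The resulting manifold is $D^p\times\Sigma^l$. ∎

### Part (2). Attaching handles

In this part $n\ge3$ and $\varepsilon>0$ are fixed. Constants may depend on all data, since every error will be made arbitrarily small.

Slow changes of metric in wide hyperbolic collars go back to Gromov and Thurston [GT] and to Farrell and Jones [FJ]. One-handles were attached at conformal infinity by Mazzeo and Pacard [MP] for Einstein metrics. Wang and Zhu [WZ] do this for negative sectional curvature, and they prove an analogue of Lemma 2 below in that setting.

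Let $W^n$ be compact, with boundary defining function $x$. A metric $g$ on its interior is *asymptotically hyperbolic* (AH) if $x^2g$ extends to a smooth metric on $W$ for which $|dx|=1$ along $\partial W$. Such a metric is complete. By [GL, Lemma 5.2], for a suitable $x$ and a suitable collar it has the form
$$g=x^{-2}(dx^2+\gamma_x),$$
where $\gamma_x$ is a family of metrics on $\partial W$, smooth up to $x=0$.

**Lemma 2.** *Let $g$ be AH and $\varepsilon$-Einstein, and let $\gamma$ be any metric on $\partial W$. Then $g$ can be changed in an arbitrarily small collar so that it remains $\varepsilon$-Einstein and equals $x^{-2}(dx^2+\gamma)$ near $\partial W$.*

*Proof.* Put $t=-\log x$ and consider metrics $dt^2+e^{2t}\gamma(t)$. Assume that the $\gamma(t)$ are uniformly positive and $C^2$-bounded, and that $|\gamma'|\le1$. The Gauss, Codazzi and Riccati equations give
$$|r(g)+(n-1)g|=O\big(|\gamma'|+|\gamma''|+e^{-t}|\nabla\gamma'|+e^{-2t}\big).$$
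Far out, first cut off $\gamma_x-\gamma_0$, which is $O(e^{-t})$ with all derivatives. Then move $\gamma(t)$ slowly along the segment from $\gamma_0$ to $\gamma$. ∎

The handles are modelled on metrics
$$dt^2+a(t)^2g_{S^{q-1}}+b(t)^2g_Y\tag{7}$$
on $\mathbb R^q\times Y^k$, where $n=k+q$ and $r(g_Y)=-\kappa g_Y$. Put $\alpha=a'/a$, $\eta=b'/b$ and $H=(q-1)\alpha+k\eta$. By (1), the equation $r=-(n-1)$ reads
$$\begin{aligned}\alpha'+H\alpha&=n-1+(q-2)a^{-2},\\ \eta'+H\eta&=n-1-\kappa b^{-2},\\ H'+(q-1)\alpha^2+k\eta^2&=n-1.\end{aligned}\tag{8}$$
Systems of this kind are well known [Bö, EW]. For $q=2$ the solutions are the black hole metrics used by Anderson [A] and by Fine and Premoselli [FP]. We need uniformity in $\kappa$, so we include a proof.

**Lemma 3.** *Let $q\ge2$ and $k\ge1$. There are solutions $a_\kappa,b_\kappa$ of (8), positive for $t>0$ and smooth in $(t,\kappa)\in\mathbb R\times[0,k-1]$, with the following properties.*

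1. *$a_\kappa$ is odd, $b_\kappa$ is even, and $a_\kappa'(0)=b_\kappa(0)=1$.*
2. *$a_{k-1}=\sinh$ and $b_{k-1}=\cosh$.*
3. *As $t\to\infty$ we have $a,b\to\infty$, $\alpha,\eta\to1$ and $\alpha',\eta'\to0$, uniformly in $\kappa$.*

*Proof.* Near $t=0$ take $z=a^2$ as the variable, and $b$, $v=a'$, $y=\eta/a$ as the unknowns. The last two equations of (8) become
$$2v\,b_z=by,\qquad2v\,v_z=\Phi,\qquad2zv\,y_z=n-1-\kappa b^{-2}-qvy-kzy^2,$$
where
$$(q-1)\Phi=n-1-k\big(n-1-\kappa b^{-2}-(q-1)vy-(k-1)zy^2\big).$$

This is an analytic system $z\,\Xi_z=F(z,\Xi,\kappa)$ for $\Xi=(b,v,y)$. Its right side vanishes at $z=0$, $\Xi=(1,1,(n-1-\kappa)/q)$. There $\partial_\Xi F$ has eigenvalues $0,0,-q/2$, none of which is a positive integer. By the classical Briot–Bouquet theorem there is a unique analytic solution with this initial value, and it is analytic in $\kappa$ as well. Solving $a'=v(a^2)$ with $a(0)=0$ gives property 1.

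Let $e$ be the difference of the two sides of the first equation in (8). The contracted Bianchi identity for (7) gives $e'=-2\alpha e$, so $a^2e$ is constant. Since $a^2e\to0$ as $t\to0$, we have $e=0$. Property 2 follows from uniqueness.

The first two equations show that $a^{q-1}b^k\alpha$ and $a^{q-1}b^k\eta$ increase as long as $b\ge1$. Hence $\alpha,\eta>0$ and $b\ge1$ for $t>0$. The third equation gives $H'\le n-1-H^2/(n-1)$, so $H\le(n-1)\coth t$. Thus $\alpha$ and $\eta$ are bounded away from $t=0$, and the solution exists for all $t$.

The right sides of the first two equations are at least 1. So $\alpha$ and $\eta$ have a positive lower bound for $t\ge2$, and $a,b\to\infty$. A linear combination of these two equations now gives $H'+H^2=(n-1)^2+o(1)$, whence $H\to n-1$. The same equations then yield $\alpha,\eta\to1$ and $\alpha',\eta'\to0$. All these estimates are uniform in $\kappa$. ∎

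For the two top indices we need a hypothesis. Say that *dimension $k$ has $\varepsilon$-caps* if, for arbitrarily large $s_0$, there is an $\varepsilon$-Einstein metric on $D^k$ which equals
$$ds^2+e^{2s}g_{S^{k-1}},\qquad s\ge s_0,$$
in a collar of the standard boundary $S^{k-1}=\{s=s_0\}$.

**Lemma 4.** *Let $g$ be an $\varepsilon$-Einstein AH metric on $W^n$, and let $K\subset\operatorname{int}W$ be compact. Let $W'$ arise from $W$ by attaching a handle of index $k$. If $k\ge n-1$, assume that dimension $k$ has $\varepsilon$-caps. Then $W'$ has an $\varepsilon$-Einstein AH metric which equals $g$ on $K$.*

*Proof.* For $k=0$, add a copy of hyperbolic space.

Let $k\ge1$ and $q=n-k$. Choose a metric $\gamma$ on $\partial W$ which equals $g_{S^{k-1}}+|dz|^2$ on the attaching region $S^{k-1}\times D^q$, and apply Lemma 2 away from $K$.

If $q=0$, the end in question is $ds^2+e^{2s}g_{S^{n-1}}$. We cut it far out and insert a cap.

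If $q\ge1$, introduce polar coordinates around the attaching sphere by
$$x=\frac{e^{-s}}{\cosh t},\qquad z=e^{-s}\tanh t\cdot\theta,\qquad\theta\in S^{q-1}.$$
For $q=1$ we omit $\theta$ and let $t\in\mathbb R$. For large $s$ the metric becomes
$$g=dt^2+\sinh^2t\;g_{S^{q-1}}+\cosh^2t\,\big(ds^2+e^{2s}g_{S^{k-1}}\big).\tag{9}$$

The points $(1/\cosh t,\ \tanh t\cdot\theta)$ fill the interior of a closed hemisphere $S^q_+$. Remove from $W$ the attaching sphere together with the set $\{s>s_0\}$. Then glue in $Y\times S^q_+$, with $Y=D^k$, along $S^{k-1}\times S^q_+$. This is the given handle attachment. For large $s_0$ the result is identified with $W'$ by a diffeomorphism that fixes $K$. It remains to extend (9) over the handle.

*The case $q=1$.* Let $g_Y$ be an $\varepsilon$-cap and put $G=dt^2+\cosh^2t\;g_Y$. Then
$$r(G)+(n-1)G=r(g_Y)+(n-2)g_Y,$$
so $G$ is $\varepsilon$-Einstein.

*The case $q\ge2$.* We first truncate the solutions of Lemma 3. On $[T,T+1]$, interpolate $\alpha$ to $\coth t$ and $\eta$ to $\tanh t$ with a fixed cutoff function, and integrate. Keep the names $a_\kappa,b_\kappa$ for the results. By property 3 we can fix $T$ so that (8) holds with error less than $\varepsilon$ for all $\kappa$ and $t$.

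Nothing has changed for $\kappa=k-1$. For $t\ge T+1$ we have
$$a_\kappa=c_1(\kappa)\sinh t,\qquad b_\kappa=c_2(\kappa)\cosh t,\tag{10}$$
with smooth positive functions $c_1,c_2$. Consequently the first two $\kappa$-derivatives of $\log a$, $\log b$, $\alpha$ and $\eta$ are bounded for $0<t<\infty$. So is $\alpha\,\partial_\kappa\log a$, because $\partial_\kappa\log a=O(t^2)$ near $t=0$.

Next we choose the metric on $Y$. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. For $s\ge s_0$ put
$$g_Y=ds^2+\ell(s)^2g_{S^{k-1}},\qquad\ell(s_0)=e^{s_0},\qquad\ell'/\ell=\chi(\delta(s-s_0)).$$
This becomes a cylinder of radius at least $e^{s_0}$. Close the cylinder by a fixed cap scaled to this radius. For $k=1$ this just means joining two intervals.

Let $\kappa=(k-1)(\ell'/\ell)^2$, extended by zero over the cap. Then
$$|r(g_Y)+\kappa g_Y|+|d\kappa|+|\nabla^2\kappa|=O(\delta+e^{-2s_0}).\tag{11}$$
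Define
$$G=dt^2+a_{\kappa(y)}(t)^2g_{S^{q-1}}+b_{\kappa(y)}(t)^2g_Y,\qquad y\in Y.$$
This metric is smooth at $t=0$, and it agrees with (9) near $\partial Y$.

Compare its Ricci tensor with that of (7) for the constant value $\kappa(y)$. The difference consists of $r(g_Y)+\kappa g_Y$ and of terms containing $d\kappa$ or $\nabla^2\kappa$. Since $b\ge1$, the bounds after (10) show that the coefficients of these terms are bounded uniformly in $t$. By (11), $G$ is $\varepsilon$-Einstein when $\delta$ is small and $s_0$ is large.

Finally put $\xi=1/\cosh t$. Near $\xi=0$, (10) gives
$$\xi^2G=\frac{d\xi^2}{1-\xi^2}+c_1^2(1-\xi^2)g_{S^{q-1}}+c_2^2g_Y .$$
The same holds for $q=1$, with $c_2=1$ and without the middle term. So the new metric is AH. ∎

**Proposition 2.** *Let $M^n$ have a proper Morse function $M\to[0,\infty)$. For each index $k\ge n-1$ that occurs, assume that dimension $k$ has $\varepsilon$-caps. Then $M$ has a complete $\varepsilon$-Einstein metric.*

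*Proof.* We may assume that the critical values are distinct. Exhaust $M$ by regular sublevel sets $\emptyset=W_0\subset W_1\subset\cdots$, with at most one critical point in each $W_{j+1}\setminus W_j$. We construct $\varepsilon$-Einstein AH metrics $g_j$ on $W_j$ by induction.

Given $g_j$, choose a compact set $K_j\subset\operatorname{int}W_j$ whose interior contains $W_{j-1}$ and the closed unit $g_j$-neighbourhood of $K_{j-1}$. Lemma 4 gives $g_{j+1}$ with $g_{j+1}=g_j$ on $K_j$. If no critical point is crossed, we only stretch a collar.

For closed $M$ the process ends after finitely many steps. Otherwise the $g_j$ stabilize on compact sets to a metric on $M$. A divergent curve must cross infinitely many of the shells $K_j\setminus K_{j-1}$, each of width at least 1. So this metric is complete. ∎

### Conclusion of the proofs

*Theorem 2* is the case of Proposition 2 in which no caps are needed.

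For the other two theorems we use a result of Wall [W]. If $W^n$ is compact and connected, $n\ge5$, and $(W,\partial W)$ is 1-connected, then $W$ has a handle decomposition on $\partial W$ without handles of index 0 or 1. The dual decomposition builds $W$ from the empty set with handles of index at most $n-2$. Apply Lemma 4 to these handles, keeping a large ball in the first 0-handle fixed, and then apply Lemma 2. We obtain:

$(*)$ *Let $W^n$, $n\ge5$, be compact and simply connected, with nonempty connected boundary. Let $\gamma$ be a metric on $\partial W$ and let $\varepsilon,R>0$. Then $\operatorname{int}W$ has an $\varepsilon$-Einstein metric which contains a hyperbolic ball of radius $R$ and equals $ds^2+e^{2s}\gamma$ on its end.*

We also need a simple observation. Far out, the metrics $d\varrho^2+\sinh^2\!\varrho\;g_{S^{n-1}}$ and $d\varrho^2+\frac14e^{2\varrho}g_{S^{n-1}}$ can be interpolated in either order over a unit interval, with curvature error $O(e^{-2\varrho})$.

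*Proof of Theorem 3.* Apply $(*)$ to the complement of an open disc in $M$, with the round metric as $\gamma$. By the observation, we can make the end isometric to the exterior of a ball in hyperbolic space. If $X$ contains a larger embedded ball, we glue the two manifolds along a common annulus. ∎

*Proof of Theorem 1.* Let $n$ be large, and let $\varepsilon_n=C/\sqrt n$ be the bound in Proposition 1. We first show that dimension $n$ has $\varepsilon_n$-caps.

The product $\mathbb R\times\Sigma$ is diffeomorphic to an open subset of $\mathbb R^3$. By induction on $l$, the product $\mathbb R^p\times\Sigma^l$ is diffeomorphic to an open subset of $\mathbb R^n$. Thus
$$S^n=(D^p\times\Sigma^l)\cup W,\qquad\partial W=S^{p-1}\times\Sigma^l .$$
The boundary $\partial W$ is connected. Since $\Sigma^l$ has codimension $p\ge3$, general position shows that $W$ is simply connected. Apply $(*)$ to $W$ with $\gamma=\gamma_*$ and $\varepsilon=\varepsilon_n$.

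Divide the metric of Proposition 1 by $n-1$. It becomes $\varepsilon_n$-Einstein, and near the boundary it equals
$$ds^2+e^{2s}\gamma_*,\qquad s\ge s_0=\log\big(L/\sqrt{n-1}\big).$$
Choose $L$ so large that $s_0$ lies in the end of $W$. Cut that end at $s=s_0$ and glue in $D^p\times\Sigma^l$. We obtain an $\varepsilon_n$-Einstein metric on $S^n$ which contains a hyperbolic ball of any prescribed radius $R$.

Remove the concentric open ball of radius $R-3$. For large $R$, the observation above lets us bring the metric into the form $ds^2+e^{2s}g_{S^{n-1}}$ near the new boundary, keeping it $\varepsilon_n$-Einstein. By the disc theorem [P], the complement of a smoothly embedded disc in $S^n$ is $D^n$ with its standard boundary parametrization. So dimension $n$ has $\varepsilon_n$-caps.

It follows that for $n\ge n_0$, where $n_0$ is absolute, both dimensions $n-1$ and $n$ have $\varepsilon_{n-1}$-caps, and $\varepsilon_{n-1}<1/4$. Every manifold has a proper nonnegative Morse function. By Proposition 2, every $M^n$ has a complete $\varepsilon_{n-1}$-Einstein metric. After scaling,
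$$-1-6\varepsilon_{n-1}<r(g)<-1 .$$

For $3\le n<n_0$, Lohkamp's theorem [L2] gives, after scaling, a complete metric with $-a(n)/b(n)<r(g)<-1$. These finitely many dimensions are covered by enlarging $C$. ∎
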